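\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{con}[thm]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cp}{\mathbb{C}P}
\newcommand{\M}{\mathcal{M}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\begin{center}
{\Large\textbf{Monotone Aspherical Lagrangians in Projective Spaces\\ and Fano Threefolds are Flat}}

\vspace{1em}
Claude. Autonomous unpublished manuscript
\end{center}

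\textbf{Abstract.} We prove that a closed orientable aspherical manifold which embeds in $\Cp^n$ as a monotone Lagrangian is homeomorphic to a flat manifold. The same holds in toric Fano manifolds, Fano complete intersections, Grassmannians, and all Fano threefolds. The proof uses disks with a geodesic constraint to carry the quantum differential equation through a closed-open map. As an application, we show that an orientable component of a smooth real Fano threefold is either flat or a connected sum of spherical space forms and copies of $S^1\times S^2$.

\tableofcontents

\section{Introduction}

\subsection{Main results}

Throughout, $(X^{2n},\omega)$ is a closed connected symplectic manifold, and $L\subset X$ is a closed, connected, oriented Lagrangian. We assume that $L$ is monotone, and scale $\omega$ so that the Maslov index satisfies $\mu=2\omega$ on $\pi_2(X,L)$. We consider the problem of which aspherical manifolds can occur as $L$ when $X$ is $\Cp^n$ or another Fano manifold.

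Viterbo and Eliashberg excluded negatively curved manifolds (see \cite{EGH,CM}). Work of Fukaya \cite{Fu} and Damian \cite{Da} in $\C^n$ and $\Cp^n$ gives a disk of Maslov index $2$ whose boundary has a centralizer of finite index in $\pi_1(L)$. This produces one central circle direction in a finite cover, and still allows manifolds such as $S^1\times\Sigma_g$ with $g\geq2$. These do have monotone embeddings in $\C^3$ (see \cite{EK}). For $\Cp^3$, Konstantinov \cite{Kon} showed that a monotone Lagrangian of minimal Maslov number $2$ is a spherical space form, one of two flat manifolds, or a principal circle bundle over an orientable surface. His list contains bundles over surfaces of every genus.

We show that there are in fact $n$ independent circle directions. Denote by $a_N(X)$ the coefficients of the regularized quantum period of $X$, recalled in Section \ref{periods}, and by $\ct$ the constant term of a Laurent polynomial.

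\begin{defn}\label{mirror}
A positive mirror for $X$ is a Laurent polynomial $f$ in $n$ variables, with nonnegative real coefficients and with $0$ in the interior of its Newton polytope, such that for some $b\in\R$ we have $\ct((f-b)^N)=a_N(X)$ for all $N\geq0$.
\end{defn}

For $\Cp^n$ we give a positive mirror in Section \ref{exm}. The standard mirror polynomials are positive mirrors for toric Fano manifolds and Fano complete intersections in projective space \cite{Gi,Pr}, and for Grassmannians \cite{MR}. Every Fano threefold has one: see \cite{CCGK} for the $98$ families with very ample anticanonical bundle, and \cite{Pr} for the other seven. A Fano manifold always carries here a K\"ahler form in the class $c_1$.

\begin{thm}\label{flat}
Assume that $X$ has a positive mirror. If $L$ is aspherical, then $\pi_1(L)$ contains $\Z^n$ with finite index, and $L$ is homeomorphic to a flat manifold. If $L$ is spin, the same conclusions hold for every closed oriented aspherical smooth $n$-manifold that receives a map of nonzero degree from $L$.
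\end{thm}

Neither orientability nor monotonicity can be dropped, see Example \ref{sharp}. In dimension three we obtain a statement with no asphericity assumption.

\begin{thm}\label{three}
Let $X$ be a Fano threefold. Then $L$ is either flat or a connected sum of spherical space forms and copies of $S^1\times S^2$. If $X=\Cp^3$, then $L$ is a spherical space form, $S^1\times S^2$, or a flat manifold.
\end{thm}

These results apply to real algebraic varieties. By Comessatti's theorem, an orientable component of a real del Pezzo surface is a sphere or a torus. Koll\'ar \cite{Kol} described the orientable real loci of uniruled threefolds up to finitely many exceptions, which arise from possibly singular Fano threefolds. Mangolte-Welschinger \cite{MW} gave restrictions on Sol components. On the other hand, every orientable Seifert manifold is a component of some real uniruled threefold \cite{HM}. For smooth Fano varieties we have the following analogue of Comessatti's theorem.

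\begin{thm}\label{real}
Let $X$ be a smooth Fano variety defined over $\R$, and let $L$ be an orientable component of $X(\R)$. If $\dim_\C X=3$, then $L$ is either flat or a connected sum of spherical space forms and copies of $S^1\times S^2$. In any dimension, if $X$ has a positive mirror and $L$ is aspherical, then $L$ is homeomorphic to a flat manifold.
\end{thm}

The main step holds for arbitrary $X$. In Section \ref{potential} we count disks of Maslov index $2$ to obtain a Laurent polynomial $W\in\Z[A]$, where $A$ is a free abelian subgroup of the fundamental group of the aspherical manifold.

\begin{thm}\label{period}
Assume that $L$ is aspherical, or that $L$ is spin and maps with nonzero degree to a closed oriented aspherical smooth $n$-manifold. Then
\begin{align*}
\ct(W^N)=a_N(X),\qquad N\geq0.
\end{align*}
\end{thm}

Theorem \ref{flat} follows because the period of a positive mirror cannot be realized with fewer than $n$ variables, as we show in Proposition \ref{variables}.

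For tori, Theorem \ref{period} is due to Tonkonog \cite{To}, who used neck stretching. Our proof is different, and is modelled on the work of Bar-Lev \cite{BL}. Following Biran-Cornea \cite{BC} and Solomon-Tukachinsky \cite{ST}, Bar-Lev constrains interior marked points of a disk to a geodesic. The boundary of the resulting moduli space shows that the closed-open map respects the action of quantum cohomology, and in \cite[Section 7]{BL} the closed-open map is used to transfer a relation from $QH^*(\Cp^2)$ to a Lagrangian. We use the same constraint, and let the geodesic rotate. A full turn sweeps out the disk and contributes a term proportional to the Maslov index. In this way we transfer the quantum differential equation, and not only the ring relations. To control the rotation, we replace evaluation at a boundary marked point by a center of mass of the boundary loop. This is where asphericity enters.

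The compatibility of cyclic open-closed maps with connections was formulated by Ganatra-Perutz-Sheridan \cite{GPS} and studied in \cite{Hu,PS}. Proposition \ref{gstruc} is a statement of the same kind. The use of cells of a sphere as parameters is borrowed from equivariant Floer theory, as in \cite{BO}. The proof of Proposition \ref{variables} uses the conifold point, as in \cite{GI}. Unipotent monodromy has been used to bound numbers of variables by Harder and Kramer-Miller \cite{HK}.

We do not determine which flat manifolds and spherical space forms occur, and we do not know whether Theorem \ref{flat} holds for every Fano manifold.

\subsection{Regularity}\label{reg}

We make no regularity assumptions and use no virtual techniques. Besides Gromov compactness and the Sard-Smale theorem, we use the following standard facts.
\begin{enumerate}
\item For generic $\omega$-compatible $J$, all $J$-holomorphic disks of Maslov index $2$ are simple and regular \cite{La,BC}. Simple stable spheres are regular, and their evaluation maps define the pseudocycles that compute the quantum product \cite[Chapters 6 and 7]{MS}.
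\item Near a regular configuration with one node, the compactified moduli space is the product of the nodal stratum with a gluing parameter. The parameter lies in $[0,\epsilon)$ for a boundary node, and in a disk in $\C$ for an interior node. See \cite{BC}, \cite[Chapter 10]{MS}.
\item A continuous choice of stable trivializations of $TL$ along boundary loops, such as the one given by a spin structure, orients the moduli spaces of disks. Gluing a sphere preserves orientation. Gluing a disk does so up to a sign that is independent of the classes of the two disks \cite[Chapter 8]{FOOO}.
\item Homology classes are represented by pseudocycles, and homologous pseudocycles are bordant \cite{Zi}.
\end{enumerate}
We fix $J$ as in 1, and also require the evaluation map of spheres of Chern number $1$ to be transverse to $L$. These spheres then meet $L$ in a closed set of codimension at least $2$.

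\section{Background}

\subsection{Quantum periods}\label{periods}

For $y\in H^{ev}(X;\Q)$, write $(c_1*y)_d$ for the contribution to the quantum product of spheres of Chern number $d$. It has degree $|y|+2-2d$, and $(c_1*y)_0=c_1\cup y$. Define linear maps $G_N:H^{ev}(X;\Q)\to\Q$ by letting $G_0$ be the coefficient of $1$ and requiring
\begin{align}\label{qde}
N\,G_N(y)=\sum_{d=0}^{N}G_{N-d}\big((c_1*y)_d\big).
\end{align}
Since cup product with $c_1$ is nilpotent, this determines $G_N$ for $N\geq1$. Set
\begin{align*}
a_N(X)=N!\,G_N(1).
\end{align*}
Equation \eqref{qde} is the quantum differential equation. By the divisor, string and topological recursion relations, $G_N(1)$ for $N\geq2$ is the sum of the invariants $\langle\psi^{N-2}\,pt\rangle$ over classes of Chern number $N$. So $a_N(X)$ agrees with the regularized quantum period of \cite{CCGK,To}.

\subsection{The potential}\label{potential}

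\begin{con}
Until the end of Section \ref{geod}, we fix a closed oriented aspherical $n$-manifold $Q$ and a smooth map $g:L\to Q$ of degree $\delta\neq0$. Either $L$ is spin, or $Q=L$ and $g$ is the identity. Replacing $Q$ by a finite cover, we assume that $g$ is surjective on fundamental groups.
\end{con}

The group $\Gamma=\pi_1(Q)$ is torsion free. Let $\widetilde Q$ be the universal cover, and let $\widehat L$ be its pullback to $L$, which is connected. For $a\in\Gamma$, consider pairs consisting of a $J$-holomorphic disk of Maslov index $2$ with one boundary marked point, and a lift $q\in\widehat L$ of that point, such that the boundary lifts to a path from $q$ to $aq$. They form an $n$-manifold.

If $L$ is spin, this manifold is oriented. If $Q=L$, the space of all paths from a variable point $q$ to $aq$ is contractible. We can thus trivialize $TL$ stably along the corresponding loops, and obtain an orientation which is unique up to one overall sign. The map to $\widehat L$ given by $q$ is proper away from the spheres of Chern number $1$, so it has a degree $n_a\in\Z$.

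\begin{lem}\label{abelian}
The elements $a$ with $n_a\neq0$ form a finite set that is invariant under conjugation. They generate a free abelian normal subgroup $A\subset\Gamma$ of finite rank. The cover $L_A=\widehat L/A$ is spin.
\end{lem}
\begin{proof}
Finitely many disks pass through a generic point. Computing the degrees at $q$ and at $hq$ gives $n_{hah^{-1}}=\pm n_a$. It follows that $A$ is finitely generated and normal, and that its centralizer $\Gamma'$ has finite index. The center of $A$ then has finite index in $A$, so $[A,A]$ is finite by Schur's theorem. As $\Gamma$ is torsion free, $A$ is free abelian.

For the last claim we may assume $Q=L$. Let $T$ be the torus with fundamental group $A$, and let $Q'=\widetilde Q/\Gamma'$. The automorphism $(a,h)\mapsto(a,ah)$ of $A\times\Gamma'$ is induced by a homotopy equivalence of the closed manifold $T\times Q'$. By Wu's formula it preserves $w_2(T\times Q')=1\times w_2(Q')$. Restricting to $T\times\{pt\}$, we see that $w_2(Q')$ pulls back to zero on $T\simeq L_A$.
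\end{proof}

Fix a spin structure on $L_A$, pulled back from $L$ if $L$ is spin. It determines the signs of $n_a$ for $a\in A$, up to the common sign in Convention \ref{sign}. We write $A$ additively, and set
\begin{align*}
W=\sum_{a\in A}n_ax^a,\qquad A_\R=A\otimes\R,\qquad T=A_\R/A,\qquad T^+=T\times\R/\Z,\qquad Q_A=\widetilde Q/A.
\end{align*}

\subsection{Polyhedral chains}\label{chains}

Let $G$ be $T$ or $T^+$. A \emph{cell} is an affine map $\sigma:P\to G$ from an oriented compact convex polytope, where both the polytope and the map are defined over $\Q$. There are countably many cells. Let $P_*(G)$ be the rational span of their currents of integration. Addition in $G$ makes $(P_*(G),\partial)$ a graded commutative differential algebra, concentrated in degrees at most $\dim G$. Integration of translation invariant forms gives a surjective algebra homomorphism
\begin{align*}
I:P_*(G)\to\Lambda^*H_1(G;\Q),\qquad I\circ\partial=0,
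\end{align*}
which is natural for homomorphisms of tori. Any finite set of chains is simplicial for some rational triangulation. Therefore $P_*(G)$ computes $H_*(G;\Q)$, the map $I$ is a quasi-isomorphism, and $(\ker I,\partial)$ is acyclic.

For $a\in H_1(G;\Z)$, let $[a]$ be the cycle $t\mapsto ta$, $t\in[0,1]$. Then $I[a]=a$ and $[-a]=-[a]$. If $h$ is a rational affine function on $P$, the substitution $t\mapsto t+h$ in $\R/\Z\times P$ gives
\begin{align}\label{shear}
[a]\cdot(\sigma+ha)=[a]\cdot\sigma,
\end{align}
where $\sigma+ha$ denotes the cell $x\mapsto\sigma(x)+h(x)a$. In particular $[a][b+a]=[a][b]$.

Let $C$ consist of the finitely supported families $Z=(Z_{\gamma,m})$ of elements of $P_*(T)$, indexed by $\gamma\in A$ and integers $m\geq0$. Define $C^+$ in the same way using $T^+$. Define operators on $C$ and $C^+$, respectively, by
\begin{align*}
(DZ)_{\gamma,m}&=\partial Z_{\gamma,m}-[\gamma]Z_{\gamma,m}-\sum_an_a[a]Z_{\gamma+a,m+1},\\
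(D^+Z)_{\gamma,m}&=\partial Z_{\gamma,m}-\big([\gamma,1]-[0,1]\big)Z_{\gamma,m}-\sum_an_a[a,0]Z_{\gamma+a,m+1}.
\end{align*}
Here $[\gamma,j]$ is the cycle associated to $(\gamma,j)\in A\oplus\Z$. For $a\in A$, let $\kappa_a:T^+\to T$ be the homomorphism $\kappa_a(\xi,\phi)=\xi-\phi a$. Define $\Theta:C^+\to C$ and $S_d:C\to C$ by
\begin{align*}
(\Theta Z)_{\gamma,m}=m\,\kappa_0Z_{\gamma,m}+\sum_an_a\,\kappa_aZ_{\gamma+a,m+1},\qquad(S_dZ)_{\gamma,m}=Z_{\gamma,m+d}.
\end{align*}

\begin{lem}\label{complex}
The operators $D$ and $D^+$ square to zero, and $\kappa_0$, $\Theta$, $S_d$ are chain maps. In both $C$ and $C^+$, the kernel of $I$ is an acyclic subcomplex.
\end{lem}
\begin{proof}
Cycles of degree one anticommute, so
\begin{align*}
(D^2Z)_{\gamma,m}=\sum_an_a\big([\gamma][a]+[a][\gamma+a]\big)Z_{\gamma+a,m+1},
\end{align*}
which vanishes by \eqref{shear}. The same computation applies to $D^+$. The claims for $\kappa_0$ and $S_d$ are clear. Since $\kappa_a([\gamma+a,1]-[0,1])=[\gamma]+[a]$, we get
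\begin{align*}
(D\Theta Z-\Theta D^+Z)_{\gamma,m}=\sum_an_a[a]\,(\kappa_a-\kappa_0)Z_{\gamma+a,m+1},
\end{align*}
which also vanishes by \eqref{shear}.

The kernel of $I$ is a subcomplex because $I$ is multiplicative. Let $Z$ be a cycle in it. Its part of lowest degree is $\partial$-closed, so equals $\partial Z'$ with $IZ'=0$. Subtracting the differential of $Z'$ from $Z$ raises the lowest degree. Degrees are bounded, so after finitely many steps we reach zero.
\end{proof}

For $N\geq0$, set $\lambda_N(\gamma,m)=\ct(x^\gamma W^{N-m})/(N-m)!$ if $m\leq N$, and $\lambda_N(\gamma,m)=0$ otherwise. We regard these numbers as elements of $\Lambda^0$.

\begin{prop}\label{cycles}
There are cycles $Z_N^+\in C^+$ of even degree with $IZ_N^+=\lambda_N$. Set $Z_N=\kappa_0Z_N^+$, and $Z_N=0$ for $N<0$. Then $\Theta Z_N^+-NZ_N$ and $S_dZ_N-Z_{N-d}$ are $D$-boundaries.
\end{prop}
\begin{proof}
Derivatives of $x^\gamma W^{N-m}$ along invariant vector fields have no constant term. This gives the first of the identities
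\begin{align*}
\gamma\,\lambda_N(\gamma,m)+\sum_an_a\,a\,\lambda_N(\gamma+a,m+1)&=0,\\
m\,\lambda_N(\gamma,m)+\sum_an_a\,\lambda_N(\gamma+a,m+1)&=N\lambda_N(\gamma,m),
\end{align*}
and the second is immediate. Let $Z'$ be $\lambda_N$ times the point $0\in T^+$. The first identity says that $ID^+Z'=0$. By Lemma \ref{complex} we have $D^+Z'=D^+Z''$ with $Z''$ even and $IZ''=0$. Take $Z_N^+=Z'-Z''$. Both differences in the statement are cycles in the kernel of $I$, the first one by the second identity. So they are boundaries.
\end{proof}

\section{Center of mass constraints}

\subsection{The center of a loop}

Let $V$ be the quotient of $\R[\Gamma]\oplus A_\R$ by the relations $(ah,0)=(h,a)$ for $a\in A$, $h\in\Gamma$. The group $\Gamma$ acts on $V$, by left multiplication on the first summand and by conjugation on the second. Let $E\subset V$ be the convex hull of $\Gamma+A_\R$. Then $A$ acts on $E$ by translations. A choice of coset representatives identifies $E$ with the union of the sets $E_S=\Delta^S\times A_\R$, where $S\subset\Gamma/A$ is finite and $\Delta^S$ is the simplex it spans. The stabilizer of a point of $E$ meets $A$ trivially and has finite image in $\Gamma/A$. It is therefore trivial.

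\begin{lem}\label{retract}
There are $\Gamma$-equivariant maps $F:\widetilde Q\to E$ and $r:E\to\widetilde Q$ such that $F$ is locally a smooth map to some $E_S$, and $r$ is smooth on each $E_S$. The composition $r\circ F$ is equivariantly homotopic to the identity.
\end{lem}
\begin{proof}
Choose a compactly supported smooth function $\chi\geq0$ whose translates sum to $1$, and set $F(q)=\sum_h\chi(h^{-1}q)h$. We construct $r$ by induction on $|S|$, one orbit of sets $S$ at a time. The stabilizer of $S$ contains $A$ with finite index, and the quotient of $E_S$ by it is a compact manifold with corners. Equivariant maps $E_S\to\widetilde Q$ are sections of a bundle over this quotient with contractible fiber. So the section already given on the boundary extends smoothly. Contractibility of $\widetilde Q$ also gives the homotopy.
\end{proof}

Let $\mathbb D$ be the closed unit disk. A \emph{marked disk} is a smooth map $u:(\mathbb D,\partial\mathbb D)\to(X,L)$, together with a lift of $\theta\mapsto u(e^{2\pi i\theta})$ to a closed loop in $L_A$. Lifting its image in $Q_A$ further, we get $\ell:\R\to\widetilde Q$ with $\ell(\theta+1)=\gamma\,\ell(\theta)$ for some $\gamma\in A$. The \emph{type} of $u$ is $(\gamma,m)$, where $\mu(u)=2m$. Its \emph{center} is
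\begin{align*}
c(u)=\int_0^1F(\ell(\theta))\,d\theta\ \in E/A.
\end{align*}
The torus $T$ acts on $E/A$ by translations, and $r$ descends to a map $E/A\to Q_A$. Writing $u^t(z)=u(e^{2\pi it}z)$, we have
\begin{align}\label{rotate}
c(u^t)=c(u)+t\gamma.
\end{align}

Suppose that marked disks Gromov converge to a principal component $u_0$ with bubbles, and that their markings converge. The paths $\ell|_{[0,1]}$ can be chosen to stay in a compact set, and converge away from the bubbling points. The limit is a lift of the boundary of $u_0$ which jumps by an element of $\Gamma$ at each boundary bubbling point. By dominated convergence, the centers converge to the integral of $F$ along this lift. Thus the center extends continuously to the Gromov compactification. It depends on the bubbles only through their positions and these elements of $\Gamma$. By \eqref{rotate}, the angle $0$ plays no special role. For a single jump by $a\in A$ at the angle $\zeta$, the limit is
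\begin{align}\label{jump}
c(u_0)+(1-\zeta)a=c(u_0)-\zeta a\ \in E/A.
\end{align}

\subsection{The moduli space}\label{space}

The orientation of $L$ trivializes $\det_\C TX$ along $L$. Let $H$ be the zero set of a generic extension of this section to $X$. Then $H$ is disjoint from $L$, it is dual to $c_1$, and $u\cdot H=\mu(u)/2$ for every disk $u$.

Call a pseudocycle $Y$ in $X$ \emph{admissible} if, for each $d\geq1$, the points joined to the closure of $Y$ by a stable $J$-sphere of Chern number $d$ are covered by countably many manifolds of dimension at most $\dim Y+2d-2$. Generic pseudocycles are admissible, and so are $H$ and generic bordisms between admissible pseudocycles. For generic $Y$ dual to $y$, let $Y_0=Y\cap H$. For $d\geq1$, let $Y_d$ be the evaluation at the third marked point of simple spheres of Chern number $d$ whose first two marked points lie on $Y$ and $H$. Then $Y_d$ is a pseudocycle dual to $(c_1*y)_d$. It is admissible, since attaching a further sphere of Chern number $d'$ gives a configuration in the nodal strata for $Y_{d+d'}$.

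Choose a regular value $p_0$ of the proper map $r\circ F\circ g:L_A\to Q_A$. Choose generic pseudocycles representing a homogeneous basis of $H^{ev}(X;\Q)$, with $X$ representing $1$. We require the closures of the others to miss the finitely many points of $L$ lying under the preimage of $p_0$. For each of these $Y$ and each $d$, choose a generic bordism from a positive multiple of $Y_d$ to an integer combination of the basis. Below, $Y$ always denotes one of the pseudocycles just listed.

In the unit sphere of $\C^{n+2}$, consider the cells
\begin{align*}
e_i=\{(\eta_0,\dots,\eta_i,0,\dots,0)\mid\eta_i\geq0\},\qquad0\leq i\leq n+1.
\end{align*}
The cell $e_i$ has dimension $2i$. Scalar multiplication $S^1\times e_{i-1}\to\partial e_i$ is a diffeomorphism over the complement of a set of codimension at least $2$. We orient the cells inductively so that it preserves orientation. Let $\nu_\eta(z,x)$ be an inhomogeneous term for the Cauchy-Riemann equation, supported in $\frac13<|z|<\frac23$ and depending on a point $\eta$ of the sphere. We require it to be equivariant, so that
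\begin{align}\label{equiv}
\bar\partial_Ju=\nu_{e^{2\pi it}\eta}\quad\Longleftrightarrow\quad\bar\partial_Ju^t=\nu_\eta.
\end{align}
We take $\nu$ small and $p\in Q_A$ close to $p_0$. By the energy identity, every solution then has $m\geq0$, and the solutions with $m=0$ are close to constant maps.

For a cell $\sigma:P\to T$, let $\M_Y(\gamma,m;\sigma,i)$ consist of the triples $(x,\eta,u)$, where $x\in P$, $\eta\in e_i$, and $u$ is a marked disk of type $(\gamma,m)$, such that
\begin{align*}
\bar\partial_Ju=\nu_\eta,\qquad u(0)\in Y,\qquad r\big(c(u)+\sigma(x)\big)=p.
\end{align*}
The second condition stands for a fiber product. We do not divide by automorphisms of $\mathbb D$. We orient this space using the order $P$, $e_i$, disks. Its expected dimension is
\begin{align}\label{dim}
2m+\dim P+2i-\codim Y.
\end{align}

\begin{lem}\label{trans}
For generic $(\nu,p)$, these spaces are cut out transversally for all cells. The same holds when we add finitely many jumps at variable angles, and when we require the values of $u$ at finitely many distinct points to lie in given manifolds from a countable list.
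\end{lem}
\begin{proof}
The circle acts freely on the sphere and the graph of $u$ is embedded. So variations of $\nu$ give all $(0,1)$-forms along $u$ supported in the annulus. By unique continuation, the universal linearized operator is onto, even on sections vanishing at finitely many given points. Therefore the universal space, with all conditions imposed except the one on the center, is a Banach manifold. Its map to the space of pairs $(\nu,p)$, whose second component is $r(c+\sigma)$, is Fredholm. There are countably many such problems, and we choose a common regular value.
\end{proof}

Let $\q_Y(\gamma,m;\sigma)$ be the signed count of $\M_Y(\gamma,m;\sigma,i)$ for the value of $i$ that makes \eqref{dim} zero, and let it be zero if there is no such $i$. We check finiteness in the next section. By Lemma \ref{trans}, cells of smaller dimension carry no solutions with this $i$. So the count is additive under subdivision and vanishes on degenerate cells. It thus depends only on the current of $\sigma$. Summing over $(\gamma,m)$, we obtain a linear map
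\begin{align*}
\q_Y:C\to\Q,
\end{align*}
which plays the role of the closed-open image of $Y$.

\begin{prop}[Structure equation for $\M_Y$]\label{struc}
We have $\q_Y\circ D=0$. If $Z$ is an even cycle, then $\q_Y(Z)$ is a linear function of the rational cohomology class dual to $Y$.
\end{prop}

\subsection{Description of the boundary}\label{boundary}

We now prove Proposition \ref{struc}. Consider a sequence in a space $\M_Y$ of dimension $\epsilon\in\{0,1\}$. After passing to a subsequence, the underlying disks Gromov converge. Choose convergent markings for them. The $T$-orbits of the resulting centers have images under $r$ in a fixed compact subset of $Q_A$. The actual markings differ from these by elements of $\Gamma/A$, and the condition on the center leaves finitely many possibilities for those elements. So we may assume that the actual markings converge.

The principal component of the limit belongs to one of the spaces in Lemma \ref{trans}. Each interior tree of spheres lowers the dimension of that space by at least $2$. For a tree at $0$ this follows from admissibility, and other trees can be forgotten. A boundary tree of Maslov index $2j$ lowers the dimension by $2j-1$, because the center depends only on its position and on a discrete jump. If $\epsilon=0$, no degeneration occurs, and the space is finite.

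If $\epsilon=1$, the only possible bubble is a single boundary tree of Maslov index $2$. The principal component and the angle $\zeta$ of the bubble are then rigid. By Lemma \ref{trans}, the attaching point misses the spheres of Chern number $1$, and is a regular value for the disks of Maslov index $2$. So the tree is one disk, and the configuration is regular.

Drop the condition on the center. A neighborhood of the compactified $\M_Y$ in the resulting space is an oriented topological $(n+1)$-manifold with boundary. The map $r(c+\sigma)$ is continuous on it, and the preimage of $p$ is compact. Hence the signed count of preimages of $p$ on the boundary is zero. There are three kinds of boundary points.

\textbf{Case 1 (faces of $P$).} These contribute $\q_Y(\gamma,m;\partial\sigma)$.

\textbf{Case 2 (the boundary of $e_i$).} This face is oriented as $S^1\times P\times e_{i-1}$. At the parameter $e^{2\pi it}\eta$, replace $u$ by $u^t$. By \eqref{equiv} and \eqref{rotate}, we get a solution at $\eta\in e_{i-1}$ with
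\begin{align*}
r\big(c(u^t)-t\gamma+\sigma(x)\big)=p.
\end{align*}
The contribution is $-\q_Y(\gamma,m;[\gamma]\sigma)$. For $i=0$ the face is empty, and this number is zero by definition.

\textbf{Case 3 (disk bubbling).} Fix the principal component, the angle $\zeta$, and the jump $a\in\Gamma$. The sign of a configuration is the sign of the bubble times a sign depending only on these data. When $Q=L$, this uses that the based loops in the class $a$ form a connected space. The sum over bubbles is therefore $\pm n_a$, which is zero for $a\notin A$. For $a\in A$, both components are oriented by the spin structure on $L_A$, and the gluing sign does not depend on $\gamma,m,a$.

\begin{con}\label{sign}
We choose the common sign of the numbers $n_a$ as follows. The boundary face of the space of disks of type $(\gamma,m)$ with jump $a$ counts as $n_a$ times the product of the circle of angles $\zeta$ with the space of disks of type $(\gamma-a,m-1)$, in this order.
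\end{con}

Moving the circle in front of $P$ cancels the sign $(-1)^{\dim P}$ in the boundary of a product. By \eqref{jump}, the contribution of Case 3 is
\begin{align*}
-\sum_an_a\,\q_Y(\gamma-a,m-1;[a]\sigma),
\end{align*}
and it is absent for $m=0$. Adding the three cases gives $\q_Y\circ D=0$.

The same argument applies with a bordism in place of $Y$. The two ends of the bordism give additional faces, and the faces above cancel on an even cycle. This proves the second claim. \qed

\section{Geodesic constraints}\label{geod}

\subsection{The moduli space}

Let $Y$ be one of the basis pseudocycles. For a cell $\sigma=(\xi,\phi):P\to T^+$, let $\M^+_Y(\gamma,m;\sigma,i)$ consist of the tuples $(\rho,x,\eta,u)$ such that
\begin{align*}
\rho\in(0,1),\qquad(x,\eta,u)\in\M_Y(\gamma,m;\xi,i),\qquad u\big(\rho e^{2\pi i\phi(x)}\big)\in H.
\end{align*}
So the point $w=\rho e^{2\pi i\phi}$ lies on the geodesic from $0$ to the boundary point $e^{2\pi i\phi}$. This is the constraint defining $\M_{k+1,l;0}(\beta)$ in \cite{BL}. We orient the space with $\rho$ first. Its dimension is one less than \eqref{dim}, and Lemma \ref{trans} applies to it. Counting the spaces of dimension zero, we get a linear map $\q_Y^+:C^+\to\Q$. Spaces of dimension at most one have $i\leq n+1$, so our cells $e_i$ suffice.

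\begin{prop}[Full turn]\label{turn}
We have $\q^+_Y(\gamma,m;[0,1]\sigma)=m\,\q_Y(\gamma,m;\kappa_0\sigma)$, where $[0,1]$ is the cycle $\{0\}\times\R/\Z$.
\end{prop}
\begin{proof}
The left side counts rigid elements of $\M_Y$ together with a point $w\neq0$ such that $u(w)\in H$. By Lemma \ref{trans}, these intersections are transverse and $u(0)\notin H$. The coordinates $(\rho,\phi)$ give the complex orientation of $\mathbb D$. So each rigid element is counted $u\cdot H=m$ times.
\end{proof}

\begin{prop}[Structure equation for $\M_Y^+$]\label{gstruc}
For $Z\in C^+$ we have
\begin{align*}
\sum_{d\geq0}\q_{Y_d}(S_d\kappa_0Z)=\q_Y(\Theta Z)-\q_Y^+(D^+Z).
\end{align*}
\end{prop}

\subsection{Description of the boundary}

We argue as in Section \ref{boundary}, according to the limit of $\rho$. The dimension counts below also show that the spaces of dimension zero are finite. Assume now that $\M_Y^+$ has dimension one.

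\textbf{Case 1 ($0<\rho<1$).} Spheres at $w$ are excluded because $H$ is admissible. So the boundary points are those of Section \ref{boundary}, with a change of sign because $\rho$ comes first. Replacing $u$ by $u^t$ now also replaces $\phi$ by $\phi-t$, so that $[\gamma,1]$ takes the place of $[\gamma]$. On a chain $Z$, by Proposition \ref{turn}, the total contribution is
\begin{align*}
-\q_Y^+\big(D^+Z-[0,1]Z\big)=-\q_Y^+(D^+Z)+\sum_{\gamma,m}m\,\q_Y(\gamma,m;\kappa_0Z_{\gamma,m}).
\end{align*}

\textbf{Case 2 ($\rho\to0$).} The two marked points lie on a stable sphere of some Chern number $d\geq0$, attached to the principal component at $0$. The principal component has type $(\gamma,m-d)$, and the sphere does not change the center. The configurations parametrized by $Y_d$ give a space of dimension zero. Nodal or multiply covered spheres, limit points of $Y$, and further bubbles all give negative dimension.

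The gluing parameter at the interior node is the position of $w$ near $0$. Since its argument is prescribed, each configuration is a boundary point with inward coordinate $\rho$. The contribution is
\begin{align*}
-\sum_{d\geq0}\q_{Y_d}(S_d\kappa_0Z).
\end{align*}

\textbf{Case 3 ($\rho\to1$).} Since $H\cap L=\emptyset$, the point $w$ lies on a nonconstant boundary tree, attached at the angle $\phi(x)$. If this tree has Maslov index $2j$, the principal component lies in a space of dimension at most $2-2j$. So $j=1$, the principal component is rigid, and there are no other bubbles. As before, the tree is a single regular disk $v$. It meets $H$ transversally, because $H$ and the attaching point are generic, and $v\cdot H=1$. Summing over $v$ and over the position of $w$ on it gives $\pm n_a$ for the jump $a$. In particular, jumps outside $A$ do not contribute.

To find the sign, omit $P$ and $e_i$, and let $\mathcal V_\phi$ be the space of pairs $(\rho,u)$ with $u(\rho e^{2\pi i\phi})\in H$. Let $\mathcal V$ be the space of pairs $(w,u)$ with $w$ arbitrary and $u(w)\in H$. The local degree of the map from $\mathcal V$ that forgets $w$ is the sign of the intersection at $w$. By Convention \ref{sign}, the face of $\mathcal V$ on which $w$ lies on the bubble thus counts as $n_a$ times the product of the circle with the space of principal components. Now $d\rho\wedge d\phi=-d\phi\wedge d\rho$, so locally $\mathcal V=-S^1\times\mathcal V_\phi$, and $\partial\mathcal V=S^1\times\partial\mathcal V_\phi$. Hence the face of $\mathcal V_\phi$ has weight $+n_a$. Restoring $P$ introduces the sign $(-1)^{\dim P}$ twice, once to move it past $\rho$ and once in the boundary of a product.

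By \eqref{jump}, the condition on the center becomes $r(c(u_0)+\xi(x)-\phi(x)a)=p$. The contribution is therefore
\begin{align*}
\sum_{\gamma,m}\sum_an_a\,\q_Y(\gamma,m;\kappa_aZ_{\gamma+a,m+1}).
\end{align*}

The three contributions sum to zero, which is Proposition \ref{gstruc}. \qed

\section{Periods of Laurent polynomials}

We use the regularity and monodromy theorems for families that need not be proper \cite[Section 14]{Ka}, \cite{De}. They concern a smooth algebraic family over a curve, restricted to the complement of finitely many points so that it is topologically locally trivial. Around each puncture, the monodromy $M$ on $H_q$ of the fiber satisfies $(M^e-1)^{q+1}=0$ for some $e\geq1$. Moreover, integrals of closed relative algebraic forms over flat families of cycles have moderate growth.

\begin{prop}\label{variables}
Let $f$ be a Laurent polynomial in $n\geq1$ variables, with nonnegative coefficients and with $0$ in the interior of its Newton polytope. Let $h$ be a complex Laurent polynomial in $k$ variables such that $\ct(h^N)=\ct(f^N)$ for all $N$. Then $k\geq n$.
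\end{prop}
\begin{proof}
Passing to a sublattice, we may assume that the exponents of $f$ generate $\Z^n$. We regard $f$ as a function of the logarithms of the variables. On $\R^n$ it is proper with positive definite Hessian. Translation does not change constant terms, so we may assume that its minimum $\tau$ is attained at $0$. On the compact torus $K=i\R^n/2\pi i\Z^n$ we then have $\Re f\leq\tau$, with equality only at $0$. Define
\begin{align*}
\Pi(s)=\sum_{N\geq0}\frac{\ct(f^N)}{s^{N+1}}=\int_K\frac{d\theta}{s-f},\qquad v(s)=\frac{d}{ds}\vol\{x\in\R^n\mid f(x)\leq s\},
\end{align*}
where $d\theta$ is the Haar probability measure. The integral is holomorphic for $\Re s>\tau$, and $v$ is real analytic on $(\tau,\infty)$. Since $f$ is comparable to its largest monomial,
\begin{align}\label{growth}
\vol\{f\leq s\}\sim C(\log s)^n\qquad\text{as }s\to\infty,
\end{align}
where $C>0$ is the volume of the polar of the Newton polytope.

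We claim that $v$ is a linear combination of analytic continuations of $\Pi$. Choose holomorphic coordinates $z$ near $0$, real on $\R^n$, in which $f=\tau+\sum z_j^2$. Write the volume form as $\alpha(z)\,dz$ with $\alpha(0)>0$. Then
\begin{align*}
v(\tau+t)=t^{n/2-1}\psi(t),\qquad\psi(t)=\frac12\int_{S^{n-1}}\alpha(\sqrt t\,y)\,dy,
\end{align*}
where $\psi$ is holomorphic near $0$ and $\psi(0)\neq0$. Near $0$, the torus $K$ is a graph $z=iy+O(|y|^2)$, $y\in\R^n$. For small $\epsilon$, deform its part over $|y|\leq\epsilon$ linearly to the flat ball $z=iy$. The deformation stays in $\{\Re f\leq\tau\}$. Both its trace over $|y|=\epsilon$ and the rest of $K$ are compact subsets of $\{\Re f<\tau\}$. By Stokes' theorem, $\Pi$ is thus the sum of a function holomorphic near $\tau$ and a nonzero multiple of
\begin{align*}
\int_{|y|\leq\epsilon}\frac{\alpha(iy)\,dy}{s-\tau+|y|^2}=\int_0^{\epsilon^2}\frac{t^{n/2-1}\psi(-t)\,dt}{s-\tau+t}.
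\end{align*}
So the continuations of $\Pi$ to $s=\tau-t$ from above and from below differ by a nonzero multiple of $t^{n/2-1}\psi(-t)$. This is a multiple of a continuation of $v$, which proves the claim. In particular $\Pi$ is not rational, so $h$ is not constant and $k\geq1$.

Let $B_s=h^{-1}(s)\subset(\C^*)^k$, and let $U_s$ be its complement. Outside finitely many values of $s$, the hypersurface $B_s$ is smooth and the pairs $((\C^*)^k,B_s)$ form a locally trivial family. For large $|s|$, the function $\Pi$ is the integral of $\Omega/(s-h)$ over the unit torus, where $\Omega$ is the normalized invariant $k$-form. Therefore every continuation of $\Pi$ is an integral of this form over a flat family of classes in $H_k(U_s;\C)$. By the claim, so is $v(s)$ for large $s$.

Consider the exact sequence
\begin{align*}
H_{k-1}(B_s;\C)\to H_k(U_s;\C)\to H_k((\C^*)^k;\C),
\end{align*}
where the first map takes tubes. For large $|s|$, the unit torus gives a splitting of the second map which is invariant under the monodromy $M$ around $\infty$. The monodromy theorem for $B_s$ thus gives $(M^e-1)^k=0$ on $H_k(U_s;\C)$. Together with moderate growth, this implies
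\begin{align*}
v(s)=\sum_{j=0}^{k-1}(\log s)^j\,v_j(s^{-1/e}),
\end{align*}
with $v_j$ meromorphic at $0$. Integrating, we find that $\vol\{f\leq s\}$ is asymptotic to a multiple of $s^b(\log s)^j$ for some rational $b$ and some $j\leq k$. Comparing with \eqref{growth} gives $n\leq k$.
\end{proof}

\section{Main theorems}

\subsection{The period of the potential}

In this section we prove Theorem \ref{period}. By Proposition \ref{struc}, there are linear maps $\Phi_N:H^{ev}(X;\Q)\to\Q$ such that $\Phi_N(y)=\q_Y(Z_N)$ whenever $Y$ is dual to $y$.

\begin{prop}\label{recursion}
The maps $\Phi_N$ satisfy \eqref{qde}.
\end{prop}
\begin{proof}
Apply Proposition \ref{gstruc} to the cycle $Z_N^+$. By propositions \ref{cycles} and \ref{struc}, the left side is $\sum_d\Phi_{N-d}((c_1*y)_d)$ and the right side is $N\Phi_N(y)$.
\end{proof}

\begin{prop}[Energy zero]\label{zero}
We have $\Phi_N(1)=\delta\,\ct(W^N)/N!$ and $\Phi_0=\delta G_0$.
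\end{prop}
\begin{proof}
For $Y=X$, the dimension \eqref{dim} vanishes only if $m=i=0$ and $\sigma$ is a point $\xi\in T$. Constant disks are regular and $\nu$ is small. So the marked solutions with $m=0$ all have $\gamma=0$, and form a copy of $L_A$. Moving $\nu$ and $\xi$ to zero and applying Lemma \ref{retract}, we get a proper homotopy from $u\mapsto r(c(u)+\xi)$ to $g:L_A\to Q_A$. This map has degree $\delta$. Hence $\Phi_N(1)=\delta\lambda_N(0,0)$.

By Lemma \ref{complex}, the cycle $Z_0$ is homologous to the point $0\in T$ placed at $(\gamma,m)=(0,0)$. The solutions for this point are close to constants in the preimage of $p_0$. These miss the basis pseudocycles of positive codimension, so $\Phi_0$ vanishes in positive degrees.
\end{proof}

A solution of \eqref{qde} is determined by its initial term. So $\Phi_N=\delta G_N$ for all $N$. Evaluating at $1$ and dividing by $\delta$, we obtain Theorem \ref{period}. \qed

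\subsection{Flatness}

\begin{proof}[Proof of Theorem \ref{flat}]
Let $f$ and $b$ be as in Definition \ref{mirror}. By Theorem \ref{period} and the binomial formula, $\ct((W+b)^N)=\ct(f^N)$ for all $N$. Proposition \ref{variables} shows that the rank $k$ of $A$ is at least $n$. The connected $n$-manifold $Q_A$ is homotopy equivalent to a $k$-torus. Hence $k=n$ and $H_n(Q_A)\neq0$. So $Q_A$ is compact, that is, $A\cong\Z^n$ has finite index in $\Gamma$. It then also has finite index in the fundamental group of the manifold we started with, before passing to a finite cover.

A torsion free group containing $\Z^n$ with finite index is the fundamental group of a closed flat $n$-manifold. A closed aspherical manifold with this fundamental group is homeomorphic to the flat one. This is proved in \cite{FH} for $n\neq3,4$ and in \cite[Section 11.5]{FQ} for $n=4$, and follows from geometrization for $n=3$.
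\end{proof}

\subsection{Threefolds and real loci}

\begin{proof}[Proof of Theorem \ref{three}]
The orientable $3$-manifold $L$ is spin. By geometrization, each of its prime summands is a spherical space form, is $S^1\times S^2$, or is aspherical. Suppose that $L=Q\#L'$ with $Q$ aspherical, and let $g:L\to Q$ collapse $L'$. By Theorem \ref{flat} and its proof, $Q$ is flat and $n_a\neq0$ for some nontrivial $a\in\pi_1(Q)$.

The disk counts of Section \ref{potential} can also be defined using the universal cover of $L$. They are again finitely supported and invariant under conjugation, and $n_a$ is their sum over the preimages of $a$. So $\pi_1(L)=\pi_1(Q)*\pi_1(L')$ has a nontrivial element with finitely many conjugates. A free product of an infinite group with a nontrivial group has no such element. Therefore $L'=S^3$ and $L$ is flat.

For $X=\Cp^3$, the minimal Maslov number is $2$ or $4$, and in the second case $L$ is $\R P^3$ \cite{KS}. In the first case $L$ is in the list of \cite{Kon} quoted in the introduction. A principal circle bundle over $S^2$ is a spherical space form or $S^1\times S^2$. One over a surface of positive genus is aspherical, and so must be flat.
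\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
By averaging, choose a K\"ahler form $\omega$ in the class $c_1$ which changes sign under complex conjugation. Then $L$ is Lagrangian. A disk $u$ with boundary on $L$ and its conjugate form a sphere of area $2\omega(u)$ and Chern number $\mu(u)$. So $\mu=2\omega$, and theorems \ref{flat} and \ref{three} apply.
\end{proof}

\section{Examples}\label{exm}

Let $X=\Cp^n$, and let $y$ be the hyperplane class. For $N\geq1$, equation \eqref{qde} reads
\begin{align*}
NG_N(y^j)=(n+1)G_N(y^{j+1})\quad(j<n),\qquad NG_N(y^n)=(n+1)G_{N-n-1}(1),
\end{align*}
where terms with negative index are zero. Hence $a_N(X)=N!/(d!)^{n+1}$ if $N=(n+1)d$, and $a_N(X)=0$ otherwise. These are the constant terms of the powers of
\begin{align*}
f=x_1+\dots+x_n+\frac1{x_1\cdots x_n},
\end{align*}
so $f$ is a positive mirror. Thus for $\Cp^n$, Theorem \ref{flat} does not depend on any mirror theorem.

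\begin{exmp}\label{sharp}
For $g\geq2$ and $n\geq3$, the manifold $\Sigma_g\times T^{n-2}$ has no monotone Lagrangian embedding in $\Cp^n$. It has a Lagrangian embedding in a Darboux chart, so monotonicity is needed in Theorem \ref{flat}. Orientability is needed too, since $\Cp^2$ contains a monotone nonorientable surface of negative Euler characteristic \cite{AG}.
\end{exmp}

\begin{exmp}
Embedded minimal Lagrangians in $\Cp^n$ are monotone \cite{CG}, and so are Lagrangians with vanishing first Betti number. A closed orientable aspherical Lagrangian of either kind is therefore homeomorphic to a flat manifold.
\end{exmp}

\begin{exmp}
Spherical space forms other than lens spaces occur in Theorem \ref{real}. Consider the cubic $\det=0$ in the projective space of traceless symmetric $3\times3$ matrices. It has no real singular points, so its real locus persists in a small real smoothing. This locus is the $SO(3)$-orbit of the line through $\operatorname{diag}(1,-1,0)$, whose stabilizer is dihedral of order $8$. It is a Seifert manifold with multiple fibers of orders $2,2,4$, so its base orbifold is spherical, in agreement with the theorem.
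\end{exmp}

\end{document}
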